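\documentclass[12pt]{article}
\usepackage[parfill]{parskip}
\usepackage{amsmath,amssymb}

\newcommand{\ZZ}{{\mathbf{Z}}}
\newcommand{\CC}{{\mathbf{C}}}
\newcommand{\PP}{{\mathbf{P}}}
\newcommand{\cF}{{\mathcal{F}}}
\newcommand{\pt}{{\rm pt}}
\newcommand{\proof}{\textbf{Proof\ }}
\newcommand{\proofofcor}{\textbf{Proof of corollary\ }}
\newcommand{\qed}{\mbox{$\Box$}}

\newtheorem{thrm}{Theorem}[section]
\newtheorem{lem}[thrm]{Lemma}
\newtheorem{cor}[thrm]{Corollary}

\title{\bf Instanton homology and the Alexander polynomial in every rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Introduction}

Kronheimer and Mrowka \cite{KM1} graded Floer's instanton homology of a knot by the eigenvalues of an operator attached to a Seifert surface. Lim \cite{L} and Kronheimer--Mrowka \cite{KM2} proved that the graded Euler characteristic is the Alexander polynomial, and Li and Ye \cite{LY} extended this to sutured manifolds. These results concern $U(2)$-bundles and rest on exact triangles.

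Instanton homology is also defined for $U(N)$-bundles \cite{KM3,DX}. Guided by the predictions of Mari\~no and Moore \cite{MM}, Daemi, Iida and Scaduto \cite[Sect.~9]{DIS} conjectured a formula for the graded Euler characteristic of the $U(3)$ knot homology. We prove this formula and its analogue for every $N$. The proof applies to all closed 3-manifolds with $b_1\geq2$, and it has a consequence for representations of knot groups.

\paragraph{Instanton homology in rank $N$}
Fix $N\geq2$. Let $Y$ be a closed connected oriented 3-manifold and $w$ a 1-cycle in $Y$. The pair is \emph{admissible} if $w\cdot\sigma$ is coprime to $N$ for some $\sigma\in H_2(Y;\ZZ)$. We then write $I(Y)$ for the instanton homology, over $\CC$, of the $U(N)$-bundle with first Chern class dual to $w$. It has a relative grading mod $4N$. For $2\leq r\leq N$ and $a\in H_*(Y)$, the slant product of $a$ with the $r$th Chern class of the universal $PU(N)$-bundle gives an operator $\mu_r(a)$ of degree $2r-\dim a$. These operators commute in the graded sense.

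Let $K$ be a knot in an integral homology sphere. As in \cite{L}, close up its complement with $(T-D^\circ)\times S^1$, where $T$ is a torus and $D$ a disk, so that meridians become $S^1$-fibers. Call the result $K^T$. A Seifert surface together with $T-D^\circ$ forms a closed surface $\widehat\Sigma$. Choose simple closed curves $c,c'\subset T-D^\circ$ meeting once and take $w=c$. The torus $R=c'\times S^1$ is oriented so that $w\cdot R=1$.

\paragraph{Generalized eigenspace decomposition}
Define the polynomial $C_N$ by $C_N(u+u^{-1})=u^N+u^{-N}$. Let $I^+(Y)$ be the simultaneous generalized eigenspace of the operators $\mu_r(\pt)$ for the eigenvalues prescribed by
$$
z^N+\sum_{r=2}^N i^{-r}\mu_r(\pt)\,z^{N-r}=C_N(z),\qquad i=\sqrt{-1}.
$$
In particular $\mu_2(\pt)$ has eigenvalue $N$ there. For $\sigma\in H_2(Y)$ and $1\leq j\leq N-1$ put $\theta_j=\pi j/N$ and
\begin{equation}\label{Aj}
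A_j(\sigma)=\frac{(-1)^j\sin\theta_j}{N}\sum_{r=2}^N i^{-r}(2\cos\theta_j)^{N-r}\mu_r(\sigma).
\end{equation}
This is an invertible change of basis among the $\mu_r(\sigma)$. Set $KHI^N(K)=I^+(K^T)$. For $n=(n_1,\dots,n_{N-1})$, let $KHI^N(K,n)$ be the subspace on which each $A_j(\widehat\Sigma)$ has generalized eigenvalue $n_j$. When $N=2$ we have $A_1=\mu_2/2$, and these are the groups of \cite{KM1,L}.

\paragraph{Statement of results}

\begin{thrm}\label{knot}
Let $N\geq2$, and let $K$ be a knot of genus $g$ in an integral homology sphere. Then $KHI^N(K,n)=0$ unless the $n_j$ are integers with $|n_j|\leq g$, and
$$
\sum_n\chi\big(KHI^N(K,n)\big)\,t_1^{n_1}\cdots t_{N-1}^{n_{N-1}}=\pm\,\Delta_K(t_1)\cdots\Delta_K(t_{N-1}),
$$
where $\Delta_K$ is the symmetrized Alexander polynomial with $\Delta_K(1)=1$.
\end{thrm}

The sign appears because we use only the relative mod 2 grading. For $N=3$ the eigenvalues of $\mu_2(\widehat\Sigma)$ and $\mu_3(\widehat\Sigma)$ are $\sqrt3\,a$ and $\sqrt{-3}\,b$, with $(a,b)=(n_1+n_2,n_1-n_2)$. Recording $(a,b)$ by $s^at^b$, the Euler characteristic is $\pm\Delta_K(st)\Delta_K(st^{-1})$. This is the formula conjectured in \cite{DIS}.

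For closed $Y$ let $H=H^2(Y;\ZZ)/{\rm torsion}$. When $b_1(Y)\geq2$, let $\Delta_Y\in\ZZ[H]$ be the symmetrized multivariable Alexander polynomial, which is defined up to sign.

\begin{thrm}\label{closed}
Let $(Y,w)$ be admissible with $b_1(Y)\geq2$. Then $I^+(Y)$ is the direct sum of subspaces $I^+(Y,\lambda)$, $\lambda\in H^{N-1}$, on which $A_j(\sigma)$ has generalized eigenvalue $\lambda_j(\sigma)$ for all $j$ and $\sigma$. In $\ZZ[H]^{\otimes(N-1)}$ we have
$$
\sum_\lambda\chi\big(I^+(Y,\lambda)\big)\,\lambda_1\otimes\dots\otimes\lambda_{N-1}=\pm\,\Delta_Y\otimes\dots\otimes\Delta_Y .
$$
\end{thrm}

The integrality of the gradings comes from the next result. It is due to Mu\~noz \cite{Mu} for $N=2$, and for $N=3$ it is the main technical theorem of \cite{DIS}. Write $\Lambda_h=\{n\in\ZZ^{N-1}:|n_j|\leq h\mbox{ for all }j\}$.

\begin{thrm}\label{eigen}
Let $\Sigma$ be a surface of genus $g\geq1$ and $w=\pm S^1\times\pt$. The set of simultaneous eigenvalues of the $A_j(\Sigma)$ on $I^+(S^1\times\Sigma)$ is $\Lambda_{g-1}$.
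\end{thrm}

\begin{cor}
Suppose $\Delta_K\neq1$. Then for every $N\geq2$ the knot group has a non-abelian representation in $SU(N)$ which sends a meridian to a scalar multiple of ${\rm diag}(1,\zeta,\dots,\zeta^{N-1})$, where $\zeta=e^{2\pi i/N}$.
\end{cor}

\textbf{Remark } Daemi and Xie \cite{DX} asked whether this holds for all non-trivial knots. It does when $N$ is divisible by 2 or 3 \cite{KM1,DIS}.

\proofofcor
We follow \cite[Sect.~5.3]{DX}. Sums of twists by characters reduce us to $N$ prime. A flat connection on $K^T$ is irreducible on $R$. In the resulting normal form the meridian has the stated holonomy, the holonomy $h$ along $c$ is diagonal, and the longitude has holonomy the commutator of $h$ with a cyclic shift. This commutator map is an $N$-fold covering of the maximal torus. So the flat connections form an $N$-fold cover of the space of representations with the given meridian.

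If these are all abelian, there are $N$ flat connections. They are non-degenerate, since $\Delta_K(\zeta^j)\neq0$ for prime $N$. Hence $\dim I(K^T)\leq N$. But Theorem~\ref{knot} gives $\dim I(K^T)\geq3^{N-1}>N$. \qed

In place of an exact triangle we cut $S^1\times Y$ along $S^1\times\Sigma$. The idea of treating such invariants as traces in a $(2+1)$-dimensional theory is due to Frohman--Nicas \cite{FN} and Donaldson \cite{D}. Deformed Mumford relations were used to find eigenvalues in rank two in \cite{Mu,KM4}. Here we obtain them in every rank from elementary modifications of bundles, in a range of energies where no bubbling occurs, and extend them beyond that range by interpolation. We do not obtain a formula when $b_1(Y)=1$, and we do not address the conjectured isomorphism of $KHI^2$ with knot Floer homology.

\section{Preliminaries}

\paragraph{Formal properties}
We use the following parts of the theory in \cite{K,KM3,DX}; see also \cite[Sect.~2]{DIS}.

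The group $I(Y)$, with its operators, depends only on $w$ mod $N$. A cobordism carrying a 2-cycle induces a map. Up to an overall sign, the map depends only on the relative homology class of the cycle. These maps compose under gluing, and they intertwine the $\mu_r$ of homologous classes. Adding $\sigma\in H_2(Y;\ZZ)$ to the cycle on a cylinder gives an operator $\varepsilon(\sigma)$ of degree $-4w\cdot\sigma$. It commutes with the other operators, and $\varepsilon(\sigma+\sigma')=\pm\varepsilon(\sigma)\varepsilon(\sigma')$, $\varepsilon(\sigma)^N=\pm1$.

If identifying the ends of a cobordism gives a closed manifold with $b^+\geq2$, its Donaldson invariant is a fixed non-zero multiple of the supertrace of the cobordism map. On a closed 4-manifold, the moduli space of energy $\kappa=c_2-\frac{N-1}{2N}c_1^2$ is empty for $\kappa<0$, and has expected dimension
$$
4N\kappa-(N^2-1)(\chi+{\rm sign})/2 .
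$$
We use the usual orientations. On a K\"ahler surface $X$ they differ from the complex orientations by $(-1)^{(N-1)(c_1^2+K_Xc_1)/2}$, up to a sign independent of the bundle. This is the computation of \cite[Sect.~7.1]{DK}, applied to the sum of a line bundle and a trivial bundle.

\paragraph{The homology of $S^1\times\Sigma$}
Let $\Sigma$ have genus $g\geq1$, and let $V_g=I(S^1\times\Sigma)$ with $w=-S^1\times\pt$. Put
$$
d=(N-1)(g-1),\qquad D_g=(N^2-1)(2g-2).
$$
The following description is in \cite{DX} and \cite[Sect.~2]{DIS}. The group $V_g$ is a graded commutative ring whose unit is the invariant of $D^2\times\Sigma$. It is generated by
$$
\alpha_r=\mu_r(\Sigma),\quad\beta_r=\mu_r(\pt),\quad\psi_r(a)=\mu_r(a)\ \ (a\in H_1(\Sigma)),\quad\varepsilon=\varepsilon(\Sigma),
$$
with $\varepsilon^N=1$. Let $\cF_m$ be spanned by the monomials of degree at most $m$, where for this purpose $\varepsilon$ has degree 0. The associated graded ring is $H^*(\mathcal N_g)[\varepsilon]/(\varepsilon^N-1)$. Here $\mathcal N_g$ is the moduli space of stable bundles of rank $N$ with fixed determinant of degree $-1$, a closed manifold of dimension $D_g$. Finally, the pairing $\langle vv'\rangle$ is non-degenerate, where $\langle\ \rangle$ is the invariant of $S^2\times\Sigma$ for a metric in which $\Sigma$ is small.

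Since $\kappa\geq0$, the functional $\langle\ \rangle$ vanishes on $\cF_{D_g-1}$. Counting dimensions with Poincar\'e duality gives
\begin{equation}\label{perp}
\cF_m=(\cF_{D_g-m-1})^\perp .
\end{equation}
By the orientation formula we can choose $q=\pm\varepsilon$, with $q^N=1$, so that the following holds up to one overall sign. For a polynomial $v$ in $\alpha,\beta,\psi$, the number $\langle q^jv\rangle$ is the sum of the integrals of $v$ over the complex-oriented moduli spaces with $N\kappa\equiv-j\bmod N$. Put $\omega=(-1)^dq$, so that $\omega^N=1$.

If a connected surface $\Sigma\subset Y$ has $w\cdot\Sigma=-1$, then removing $D^2\times\Sigma$ from $[0,1]\times Y$ makes $I(Y)$ a module over $V_g$. So eigenvalues on $I(Y)$ are also eigenvalues on $V_g$.

A mapping class acts on $V_g$, up to sign, by fixing $\alpha_r,\beta_r,\varepsilon$ and acting on the $\psi_r(a)$ through $H_1(\Sigma)$. By Zariski density this extends to an algebraic action of $Sp(2g,\CC)$, which preserves the filtration and the pairing.

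Let $\Gamma=\CC^{N-1}\times\CC^*$. Define $Z(Y,\sigma)\in\ZZ[\Gamma]$ by recording the Euler characteristics of the generalized eigenspaces of $(A_1(\sigma),\dots,A_{N-1}(\sigma),\varepsilon(\sigma))$ on $I^+(Y)$. For $\varphi\in Sp(2g,\CC)$, define $\chi_g(\varphi)\in\CC[\Gamma]$ by recording the supertraces of $\varphi$ on the generalized eigenspaces of $(A_1(\Sigma),\dots,A_{N-1}(\Sigma),\omega)$ on $V_g^+=I^+(S^1\times\Sigma)$. We write $\chi_g(x_1,\dots,x_g)$ if $\varphi$ has eigenvalues $x_s^{\pm1}$. The symbol $\doteq$ denotes equality up to sign and up to a group element $[0,\eta]$ with $\eta^{2N}=1$.

\paragraph{Reduction to mapping tori}
Put $\Delta_\varphi(t)=t^{-g}\det(t-\varphi)$. For a primitive class $\sigma\in H_2(Y)$, let $\Delta_{Y,\sigma}(t)$ be the symmetrized order of the first homology of the infinite cyclic cover dual to $\sigma$.

\begin{lem}\label{trace}
Suppose $b_1(Y)\geq2$, and $\Sigma\subset Y$ is connected of genus $g\geq1$ with $w\cdot\Sigma=-1$. There are $l\geq0$, an element $\varphi\in Sp(2g+2l,\ZZ)$ and Dehn twists $\tau_1,\dots,\tau_l$ in distinct handles such that $\varphi_k=\tau_1^{k_1}\cdots\tau_l^{k_l}\varphi$ has these properties.

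(a) $\chi_{g+l}(\varphi_k)$ has degree at most $N-1$ in each $k_s$, and the coefficient of $(k_1\cdots k_l)^{N-1}$ is $\doteq Z(Y,\Sigma)$.

(b) $\Delta_{\varphi_k}$ has degree at most $1$ in each $k_s$, and the coefficient of $k_1\cdots k_l$ is $\pm\Delta_{Y,\Sigma}$.

If $\Sigma$ is a fiber, we may take $l=0$ and $\varphi$ the monodromy.
\end{lem}

\proof
Add to $\Sigma$ a handle with dual curves $a,b$. Attaching a 2-handle along $b$ gives a cobordism $C$ back to $\Sigma$. Then $S^1\times C$ and its reverse give adjoint maps $\pi_b\colon V_{g+1}\to V_g$ and $\iota_b\colon V_g\to V_{g+1}$. Both commute, in the graded sense, with the generators coming from $\Sigma$, and $\pi_b$ kills all multiples of the $\psi_r(b)$. For $J\subset\{2,\dots,N\}$ write $\psi_J(a)=\prod_{r\in J}\psi_r(a)$. Write $\Psi(a)$ for the full product, which has degree $N^2-1$.

Capping both ends of $S^1\times C$ gives $\partial(D^2\times C)$. Its non-empty moduli spaces have dimension at least $D_g+N^2-1=D_{g+1}-(N^2-1)$. So (\ref{perp}) shows that $\pi_b\psi_J(a)=0$ for proper subsets $J$, that $\pi_b\Psi(a)=\gamma\in\CC[\varepsilon]$, and that $\iota_b(1)\in\cF_{N^2-1}$.

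Use the torus in $Sp(2g+2,\CC)$ which gives $b$ weight 1 and $a$ weight $-1$. By adjointness $\iota_b(1)$ is orthogonal to every weight other than $1-N$, so it has weight $N-1$. Hence $\iota_b(1)=\gamma'\Psi(b)$ with $\gamma'\in\CC[\varepsilon]$. Handle cancellation gives $\pi_a\iota_b=\pm1$, and therefore $\gamma\gamma'=\pm1$.

The twist $\tau_b^k$ sends $\psi_r(a)$ to $\psi_r(a)+k\psi_r(b)$, with a suitable choice of its direction. Comparing on monomials, $\tau_b^k$ has degree at most $N-1$ in $k$, and
\begin{equation}\label{twist}
\iota_b\pi_b=\pm\,(\mbox{coefficient of $k^{N-1}$ in }\tau_b^k).
\end{equation}
We also note, for later use, that $\iota_b$ identifies $V_g$ with the weight $N-1$ subspace $\Psi(b)V_{g+1}$.

Now cut $Y$ along $\Sigma$ to get a cobordism $M$, and let $\Phi$ be the map of $V_g$ induced by $S^1\times M$. We compute the invariants of $S^1\times Y$ by cutting along $Y$ and by cutting along $S^1\times\Sigma$. This gives
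$$
{\rm Str}(v\,|\,I(Y))=\pm{\rm Str}(v\Phi\,|\,V_g)
$$
for all polynomials $v$ in $\alpha,\beta,\varepsilon$, and so for the projections to generalized eigenspaces.

A Heegaard splitting expresses $M$ as $l$ 1-handles, a mapping class $\varphi$, and $l$ 2-handles along curves $b_1,\dots,b_l$. The cycle $w\cap M$ is homologous to a vertical arc plus a cycle $w'$ on the Heegaard surface $\Sigma'$. The cylinder carrying the extra cycle $S^1\times w'$ induces a module map of $V_{g+l}$. This map sends $1$ to $\pm1$, since $S^1\times w'$ bounds in $D^2\times\Sigma'$. Thus $w'$ may be ignored, and $\Phi=\pm\pi_{b_1}\cdots\pi_{b_l}\,\varphi\,\iota_{b_l}\cdots\iota_{b_1}$. Part (a) follows from (\ref{twist}) and the cyclic property of the supertrace.

For (b), note that $Y$ is obtained from the mapping torus of $\varphi$ by surgery on the $b_s$ with the surface framing. The Alexander module of the complement of these curves is generated by $H_1(\Sigma')$ and meridians $m_s$, with relations $tx=\varphi x+\sum_s(\varphi x\cdot b_s)m_s$. Adding the relations $m_s=k_sb_s$ gives a square matrix with determinant $\pm\det(t-\varphi_k)$. Adding $b_s=0$ instead presents the module of $Y$. The determinant is linear in each added row, which proves (b). \qed

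\paragraph{Relations from elementary modifications}
Put
$$
P(z)=z^N+\sum_r i^{-r}\beta_rz^{N-r},\qquad\alpha(z)=\sum_r i^{1-r}\alpha_rz^{N-r},
$$
and define $F=1+O(z^{-1})$ by $F'/F=-\alpha/P$. All series are expanded at infinity, with $P^{1/N}=z+O(z^{-1})$. We write $[z^k]$ for the coefficient of $z^k$.

\begin{lem}\label{hecke}
Let $\delta\equiv-1\bmod N$, $m\geq0$ and $e=d+|\delta|+m$. Modulo the ideal generated by the $\psi_r(a)$, the element
$$
[z^{-1}]\ z^m\,\frac{(P')^g}{P}\left(P^{-\delta/N}F-\omega P^{\delta/N}F^{-1}\right)
$$
of $V_g$ equals an element of $\cF_{2e-4N}$ of degree $2(d-\delta+m)\bmod4N$.
\end{lem}

\proof
On $\PP^1\times\Sigma$ with $\Sigma$ small, instantons correspond to holomorphic bundles whose restriction to the generic fiber $\Sigma$ is stable. Let $M_k$ be the moduli space with fixed determinant, fiber degree $-1$ and $\kappa=k/N$. It is empty for $k<0$. For $k<N$ there is no bubbling. Equivalently, stable torsion-free sheaves of this type are locally free. So $M_k$ is then projective, and it has a universal bundle.

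We need two standard facts about virtual classes. First, for compact $M_k$ the complex-oriented gauge-theoretic fundamental class is the algebraic virtual class. Indeed it is the localized Euler class of the holomorphic Fredholm section given by the $(0,2)$-curvature, and both classes are obtained by intersecting the normal cone of the Kuranishi models with the zero section (see \cite[Sect.~2]{Br}, and \cite{S1} for the method of comparison). Second, the virtual class of a projective scheme with a perfect obstruction theory depends only on the scheme and the $K$-theory class of the virtual tangent bundle \cite[Theorem~4.6]{S2}.

Suppose that $k$ and $k'=k+\delta$ are both less than $N$. Fix a fiber $\Sigma_0$. Let $\mathcal J$ be the Jacobian of line bundles $L$ on $\Sigma_0$ with $-1-N\deg L=\delta$. Let $Q$ parametrize $E\in M_k$, $L\in\mathcal J$ and a non-zero map $L\to E|_{\Sigma_0}$ up to scale. Let $Q'$ parametrize $E'\in M_{k'}$, $L\in\mathcal J$ and a non-zero map $E'|_{\Sigma_0}\to L$ up to scale.

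If $L\to E|_{\Sigma_0}$ is a subbundle with quotient $W$, then $E'=\ker(E\to W)$ is a bundle of energy $(k+\delta)/N$, with a surjection $E'|_{\Sigma_0}\to L$. The inverse construction is $E=\ker(E'\to L)\otimes\mathcal O(\Sigma_0)$. Neither changes the generic fiber. If a map in $Q$ had $j>0$ zeros, modification along its saturation would give a stable bundle of energy $k'/N-j<0$. Likewise a map in $Q'$ with $j>0$ zeros would give one of energy $k/N-j<0$. So the maps have no zeros. The constructions work in families, and $Q\cong Q'$ as schemes.

Write $\chi$ and $\chi_0$ for the $K$-theory classes of $R{\rm Hom}$ on the surface and on $\Sigma_0$. Apart from equal trivial summands, the virtual tangent bundles of $Q$ and $Q'$ are
$$
-\chi(E,E)+\chi_0(L,E)\qquad\mbox{and}\qquad-\chi(E',E')+\chi_0(E',L).
$$
Since $\Sigma_0$ has trivial normal bundle, $\chi(E',E')=\chi(E,E)-\chi_0(L,W)+\chi_0(W,L)$. Both $E$ and $E'$ restrict to $L+W$ in $K$-theory. Hence the two tangent classes agree, and so do the virtual classes.

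On $Q=Q'$ let $z=c_1(E)/N-c_1(L)$, with the universal bundles restricted to a point of $\Sigma_0$. Using $E'$ gives the same class. Represent $\chi_0(L,E)$ on $M_k\times\mathcal J$ by a map of bundles $\mathcal A\to\mathcal B$. Then $Q$ is the zero scheme in $\PP(\mathcal A)$ of a section of $\mathcal B(1)$. The push-forward of $z^m$ is therefore the coefficient of $z^{-1}$ in $z^m$ times the Euler class of $\mathcal B-\mathcal A$ twisted by $z$. By Grothendieck--Riemann--Roch, its integral over $\mathcal J$ is a universal polynomial $R_+$ in $\alpha,\beta,\psi$ of degree $2(d-\delta+m)$.

To compute $R_+$ modulo $\psi$, write the Chern roots of $E\otimes(\det E)^{-1/N}$ on $\Sigma_0$ as $y_s+a_s[\pt]$. For the moment omit the powers of $i$ from $P$ and $\alpha$, so that $P=\prod(z+y_s)$ and $F=\prod(1+y_s/z)^{-a_s}$. If $\Theta$ is the theta class, the normalized index bundle has Chern character
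$$
\sum_s\exp(y_s)\,(a_s+\delta/N+1-g-\Theta).
$$
The Euler class in question is thus $P^{g-1-\delta/N}F\exp(\Theta P'/P)$. Since $\int\Theta^g=g!$,
$$
R_+\equiv[z^{-1}]\,z^m(P')^gP^{-1-\delta/N}F .
$$
For $Q'$ the same computation applies with the signs of $y_s,a_s,\delta,z$ reversed. It gives $(-1)^{d+\delta}R_-$, where $R_-$ has degree $2(d+\delta+m)$ and
$$
R_-\equiv[z^{-1}]\,z^m(P')^gP^{-1+\delta/N}F^{-1}.
$$

A monomial $v$ in $\alpha,\beta,\psi$ can be evaluated on another fiber, where $E=E'$. So $\int_{M_k}R_+v=(-1)^{d+\delta}\int_{M_{k'}}R_-v$. If $2e+\deg v<D_g+4N$, then only $k,k'<N$ can contribute to the pairing of $q^jv$ with $R_+-(-1)^{d+\delta}qR_-$. This pairing therefore vanishes, and by (\ref{perp}) the element lies in $\cF_{2e-4N}$. Restoring the powers of $i$ changes the ratio of the two terms by $(-1)^\delta$, which gives the stated form. \qed

\paragraph{Tori and excision}

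\begin{lem}\label{torus}
The algebra $V_1$ is a sum of $N$ lines, one for each value of $\omega$. On each, $\alpha_r=0$ and $P(u+\omega/u)=u^N+u^{-N}$. In particular $V_1^+$ is the line $\omega=1$.
\end{lem}

\proof
We have $V_1=\CC[\omega]/(\omega^N-1)$. The eigenvalues of $\sigma\mapsto\mu_r(\sigma)$ form a finite subset of $H^2(T^3;\CC)$. It is invariant under the level $N$ congruence subgroup of $SL(3,\ZZ)$, so it is $\{0\}$. Hence $\alpha=0$ and $F=1$.

Put $v=P^{1/N}$. Lemma~\ref{hecke} with $\delta=-1$ says that $[z^{-1}]z^m(v+\omega/v)'=0$ for $m\leq2N-2$. So $v+\omega/v=z+O(z^{1-2N})$. With $z=u+\omega/u$ this gives $P=u^N+O(z^{-N})$, which determines the polynomial $P$. \qed

Consequently, if $R\subset Y$ is a torus with $w\cdot R=\pm1$, then on $I^+(Y)$ the $A_j(R)$ are nilpotent and $\varepsilon(R)$ has a single eigenvalue. Thus
\begin{equation}\label{addR}
Z(Y,\sigma-R)\doteq Z(Y,\sigma).
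\end{equation}
Lemma~\ref{torus} also gives Floer's excision theorem for $I^+$ along such tori, by the argument of \cite[Theorem~7.7]{KM1}. Either composite of the excision cobordism with its reverse contains a copy of $S^1\times R$. Cutting there and inserting two copies of $D^2\times R$ gives a product cobordism. As $V_1^+$ is one-dimensional, this changes the map on $I^+$ by a non-zero scalar. So the excision cobordism induces an isomorphism $I^+(Y_1)\otimes I^+(Y_2)\cong I^+(Y)$ of definite parity.

Put $B(x)=\chi_2(x,1)\in\ZZ[\Gamma][x^{\pm1}]$. It satisfies $B(x^{-1})=B(x)$. For an integer $p$, a superscript $(p)$ denotes the effect of the $p$th power map of $\Gamma$.

\begin{lem}\label{B}
(a) $\chi_g(x_1,\dots,x_{g-1},1)\doteq B(x_1)\cdots B(x_{g-1})$.

(b) $B$ has degree $N-1$ in $x$, with leading coefficient $\doteq1$, and $B^{(-1)}\doteq B$.

(c) $B(1)^{(p)}\doteq\prod_{x^p=1}B(x)$ for all $p\geq1$.

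(d) $B(1)\neq0$.
\end{lem}

\proof
Given $\varphi\in SL(2,\ZZ)^{g-1}$, realize its factors on disjoint one-holed tori in a surface $\widehat\Sigma$ of genus $g$. Extend by the identity on the last handle, which contains curves $c,c'$ meeting once. Let $Y$ be the mapping torus, with $w=c$ and $R=c'\times S^1$. The class $\widehat\Sigma-R$ is the image of $\widehat\Sigma$ under a Dehn twist along $R$. So it is a fiber with the same monodromy, and it has intersection $-1$ with $w$. By (\ref{addR}) and Lemma~\ref{trace},
$$
Z(Y,\widehat\Sigma)\doteq\chi_g(\varphi\times1).
$$
Excision along the tori $R$ assembles $Y$ from $g-1$ manifolds of this kind with genus two fibers. In the excision cobordisms $\widehat\Sigma$ is homologous to the sum of their fibers. This proves (a) for integral $\varphi$. The factor hidden in $\doteq$ takes finitely many values, so one value occurs on a Zariski dense set, and (a) holds identically.

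The fiber $-\widehat\Sigma-R$ has the inverse monodromy and also has intersection $-1$ with $w$. In the same way this gives $B^{(-1)}\doteq B$. The weights of $V_2$ for its first handle are at most $N-1$, and the weight $N-1$ subspace is a copy of $V_1$. With Lemma~\ref{torus} this proves (b).

Now let $Y=S^1\times\widehat\Sigma$ with $g=2$. The class $p\widehat\Sigma-R$ is a fiber. It is a connected $p$-fold cyclic cover of $\widehat\Sigma$, and the monodromy generates the deck group. The characteristic polynomial is $(t^p-1)^2(t-1)^2$. So (a) gives $Z(Y,p\widehat\Sigma-R)\doteq\prod_{x^p=1}B(x)$, while (\ref{addR}) gives $Z(Y,p\widehat\Sigma-R)\doteq B(1)^{(p)}$. This proves (c).

For (d), the supertrace of $\varepsilon(\widehat\Sigma)$ on $I(Y)$ is a non-zero multiple of the count of flat connections on $T^2\times\widehat\Sigma$ with cycle $S^1\times c+\widehat\Sigma$. (Counts of this kind appear in \cite{K}.) Such connections exist: send the generators of $\pi_1(T^2)$ to clock and shift matrices $X,X'$, and a loop $a$ in $\widehat\Sigma$ to $X^{\pm a\cdot c}$. Every such connection is irreducible on $T^2$, where its adjoint bundle therefore has no cohomology. So they are all non-degenerate. They have the same sign because the manifold is K\"ahler, and the supertrace is non-zero.

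By Lemma~\ref{torus}, $I(Y)$ is the sum of $N$ generalized eigenspaces of $\mu_2(\pt)$, one of which is $I^+(Y)$. Multiplication by $e^{\pi i\lfloor k/2\rfloor/N}$ in degree $k$ permutes them cyclically. It commutes with $\varepsilon(\widehat\Sigma)$, which has degree zero. Hence the supertrace on $I^+(Y)$ is non-zero, and $B(1)\doteq Z(Y,\widehat\Sigma)\neq0$. \qed

\paragraph{An interpolation lemma}
Put $\xi=e^{\pi i/N}$ and $z_j=2\cos\theta_j$. Define
$$
p_m(n)=\sum_jn_j(\xi^{jm}-\xi^{-jm}),\qquad\omega(n)=\prod_j\xi^{2jn_j},
$$
the latter for integral $n$. The forms $p_1,\dots,p_{N-1}$ are coordinates on $\CC^{N-1}$. The \emph{weight} of a polynomial in $n$ is its degree when $p_m$ is given degree $m$.

\begin{lem}\label{interp}
Let $h\geq1$ and $\omega_0^N=1$. A polynomial $f$ of weight less than $(N-1)h$ which vanishes on $\{n\in\Lambda_h:\omega(n)=\omega_0\}$ is zero.
\end{lem}

\proof
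We first show that $f$ vanishes on all of $\Lambda_h$. To an $N$-tuple $x$ of distinct $2N$th roots of unity associate the point $n\in\Lambda_1$ given by
$$
n_j=\#\{s:x_s=\xi^j\}-\#\{s:x_s=\xi^{-j}\}.
$$
Every point of $\Lambda_1$ arises in this way. Moreover $p_m=\sum_s(x_s^m-x_s^{-m})$ and $\omega(n)=\prod_sx_s^2$. Let $\nu$ be the measure on $\Lambda_1$ obtained by giving $x$ mass $|\mathcal V(x)|^2$, where $\mathcal V$ is the Vandermonde determinant. We claim that
\begin{equation}\label{design}
\int\omega(n)^{-k}f_0\,d\nu=0\qquad\mbox{if $k\not\equiv0\bmod N$ and $f_0$ has weight $<2(N-1)$.}
\end{equation}
By complex conjugation we may assume $1\leq k\leq N/2$. The integral is the inner product of $f_0\mathcal V$ with $\omega^k\mathcal V$ over all $N$-tuples of $2N$th roots of unity. Monomials are orthogonal unless their exponents agree mod $2N$. Multiplication by $p_m$ moves one exponent a distance $m$. So the integral vanishes unless the set $\{0,\dots,N-1\}$ can be moved to $\{2k,\dots,2k+N-1\}$, on a circle of length $2N$, through a total distance less than $2(N-1)$. But such a move increases the sum of the distances to the point $k-\frac12$ by
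$$
\sum_{s=0}^{2k-1}\left(N-2|s-k+\tfrac12|\right)=2k(N-k)\geq2(N-1).
$$
This proves (\ref{design}).

The convolution $\nu^{*h}$ has support $\Lambda_h$. It satisfies (\ref{design}) for weights less than $2(N-1)h$, because each term of the expanded integrand has a factor of weight less than $2(N-1)$. The $p_m$ are imaginary on $\Lambda_h$, so this applies to $|f|^2$. Hence $\int|f|^2d\nu^{*h}$ is $N$ times the integral over $\{\omega(n)=\omega_0\}$, which is zero. So $f$ vanishes on $\Lambda_h$.

Suppose $f\neq0$, and let $f_k$ be its part of top ordinary degree $k\geq1$. Then $f_k$ lies in the ideal generated by the $n_j^{2h+1}$. We pass to symmetric polynomials, as in the functional models of \cite{FS}. The forms $\ell_a=\sum_jn_j\sin\theta_j\,z_j^a$, $0\leq a\leq N-2$, are triangularly related to the $p_{a+1}$. Write $f_k$ in terms of them, and replace each product $\ell_{a_1}\cdots\ell_{a_k}$ by the symmetrization of $y_1^{a_1}\cdots y_k^{a_k}$. This gives a symmetric polynomial $\tilde f\neq0$ with
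$$
f_k=\sum_{j_1,\dots,j_k}\tilde f(z_{j_1},\dots,z_{j_k})\prod_sn_{j_s}\sin\theta_{j_s}.
$$
Thus $\tilde f$ vanishes at every point of the grid $\{z_1,\dots,z_{N-1}\}^k$ in which no value is repeated more than $2h$ times.

Let $\prod y_s^{a_s}$ be the lexicographically leading monomial of $\tilde f$. Then $a_s+1\leq N-1$ and $\sum(a_s+1)<(N-1)h$. Divide the indices greedily into consecutive groups, each with $\sum(a_s+1)\leq N-1$. Two consecutive groups have total at least $N$, so there are at most $2h$ groups. Multiply $\tilde f$ by the Vandermonde determinants of the groups. The product vanishes on the whole grid, so its leading monomial has an exponent at least $N-1$. But that monomial has exponent at most $a_s+(\mbox{size of the group of }s)-1\leq N-2$ in each $y_s$. This is a contradiction. \qed

\section{Proofs}

\paragraph{The relations at an eigenvalue}
Let $g=h+1\geq2$, and let $(n,\omega)\in\Gamma$ be a simultaneous eigenvalue on $V_g^+$. The corresponding homomorphism $V_g\to\CC$ kills the $\psi_r(a)$ and sends $P$ to $C_N$. Put
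$$
z=u+u^{-1},\qquad U=\frac{u^N-u^{-N}}{u-u^{-1}}=\prod_j(z-z_j),\qquad\partial=u\frac{d}{du}.
$$
Then $P'=NU$. By Lagrange interpolation at the $z_j$, formula (\ref{Aj}) is equivalent to
$$
-\frac{\alpha(z)}{U}=\sum_j\frac{2i\,n_j\sin\theta_j}{z-z_j}=\sum_{m\geq1}p_m(n)u^{-m}.
$$
So $\alpha_r$ has weight $r-1$. Define the series in $u^{-1}$
$$
G_n(u)=U^h\prod_j\left(\frac{1-\xi^j/u}{1-\xi^{-j}/u}\right)^{n_j}=u^d+\cdots,
$$
and a functional on Laurent polynomials by
$$
\ell(f)=[u^0]\ f(u)\big(G_n(u)-\omega\,G_{-n}(u^{-1})\big).
$$
By inspection, $\ell=0$ if and only if $n\in\Lambda_h$ and $\omega=\omega(n)$. Indeed $\ell=0$ forces $G_n$ to be a Laurent polynomial, and for $n\in\Lambda_h$ we have $G_n(u^{-1})=\omega(n)G_{-n}(u)$.

Both $P/(u^N-u^{-N})$ and $P^{1/N}/u$ are $1+O(u^{-2N})$. If we replace them by 1, then $F$ becomes $G_n/U^h$, and the element in Lemma~\ref{hecke} becomes $N^g\ell(u^{-\delta}z^m)$. The error has weight at most $e-2N$. So there are polynomials $r_{\delta,m}$, independent of the eigenvalue, such that
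\begin{equation}\label{rel}
\ell(u^{-\delta}z^m)=r_{\delta,m}(n,\omega),\qquad\mbox{weight of $r_{\delta,m}$ in $n$}\leq d+|\delta|+m-2N .
\end{equation}
When $g=2$, $\delta=-1$ and $m<N$, the right side is zero. For $m=N$ it is independent of $\omega$ as well as of $n$. This is because an element of $\cF_0$ of degree $0\bmod4N$ is a scalar, and at this order the replacement affects only the term without $\omega$.

\paragraph{Genus two}
Write $t^n=t_1^{n_1}\cdots t_{N-1}^{n_{N-1}}$.

\begin{lem}\label{two}
Every $(n,\omega)$ occurring in $B$ has $n\in\Lambda_1$ and $\omega=\omega(n)$. Writing $t^n$ for this element of $\Gamma$, we have
$$
B(x)=\pm\prod_j(t_j+t_j^{-1}-x-x^{-1}).
$$
\end{lem}

\proof
Put $\ell_k=\ell(u^k)$. At an eigenvalue with $n=0$ we have $\ell_k=(1-\omega)[u^k]U$. The relations $\ell_1=\ell_0+\ell_2=0$ from (\ref{rel}) then force $\omega=1$. Such an eigenvalue occurs in the leading coefficient of $B$, which is therefore $\pm1$. It follows from Lemma~\ref{B}(b) that $B^{(-1)}=B$. Evaluating at $(0,1)$ also shows that the constant $r_{-1,N}$ is zero.

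Let $(n,\omega)$ occur in $B$, so that $(-n,\omega^{-1})$ occurs too. Applying (\ref{rel}) to both gives
$$
\ell_{1+m}+\ell_{1-m}=0,\qquad\ell_{-1+m}+\ell_{-1-m}=0\qquad(|m|\leq N).
$$
For $E_k=\ell_{k+1}+\ell_{k-1}=\ell(zu^k)$ these imply $E_m=-E_{-m}$ and $E_m=-E_{2-m}$ for $0\leq m\leq N$. Hence $E_k=0$ for $|k|\leq N$.

Let $S_\pm$ be the truncation of $zG_{\pm n}$ to the powers $u^k$ with $|k|\leq N$. We have shown that $S_+(u^{-1})=\omega S_-(u)$. The product $S_+S_-$ agrees with $z^2G_nG_{-n}=z^2U^2$ in non-negative degrees. Both are symmetric under $u\mapsto u^{-1}$, so they are equal. The rational function $G=S_+/z$ therefore satisfies $G(u)G(u^{-1})=\omega U^2$.

Away from $0$ and $\infty$, $G$ can have only simple poles at $u=\pm i$, and the last identity allows at most one of them. The sum of the two residues is the difference between the coefficients of $u^{-1}$ in the expansions of $G$ at $\infty$ and at $0$. This is $\ell_1=0$. So $G$ is a Laurent polynomial. Comparing roots gives $G=G_{n'}$ with $n'\in\Lambda_1$ and $\omega=\omega(n')$. Since $G$ and $G_n$ have the same first $N$ coefficients, $n=n'$.

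We may now regard $B$ as a Laurent polynomial $B(t;x)$ of degree at most one in each $t_j^{\pm1}$. Let $x_1,\dots,x_{2N-2}$ be its roots in an algebraic closure of $\mathbf Q(t_1,\dots,t_{N-1})$. By Lemma~\ref{B}(c) and (d),
$$
\prod_s(1-x_s^p)^2=B(t_1^p,\dots,t_{N-1}^p;1)^2\neq0\qquad\mbox{for all }p\geq1 .
$$
In particular no $x_s$ is a root of unity. Let $\Pi$ be the multiplicative group generated by the $x_s$ and the $t_j$. For distinct $y\in\Pi$ the sequences $(y^p)_{p\geq1}$ are linearly independent. So $\prod(1-[x_s])^2=B([t];1)^2$ in the group ring $\ZZ[\Pi]$.

View this as an identity of functions on ${\rm Hom}(\Pi,\CC^*)$. The left side vanishes at a character $\rho$ to order twice the number of $s$ with $\rho(x_s)=1$. The right side is invariant under translation by any $\rho$ with all $\rho(t_j)=1$. Comparing with the trivial character, such a $\rho$ has $\rho(x_s)=1$ for all $s$. Thus each $x_s$ is a monomial in the $t_j$. By the symmetry in $x$,
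$$
B=\pm\prod_{s=1}^{N-1}(t^{v_s}+t^{-v_s}-x-x^{-1}),\qquad0\neq v_s\in\ZZ^{N-1}.
$$
The degree in $t_j$ is $\sum_s|v_{s,j}|\leq1$. So the $v_s$ are the standard basis vectors, up to sign and order. \qed

\paragraph{Theorem~\ref{eigen}}
Reversing the orientations of both $S^1$ and $\Sigma$ exchanges the two choices of $w$, so we work with $V_g$. The case $g=1$ is Lemma~\ref{torus}. Let $h=g-1\geq1$. By Lemmas~\ref{B}(a) and~\ref{two} there is a constant $\eta$ such that $(n,\eta\,\omega(n))$ is an eigenvalue on $V_g^+$ for every $n\in\Lambda_h$. It remains to exclude other eigenvalues.

At these points, (\ref{rel}) with $\delta=-1$ and $m=0$ reads
$$
(1-\eta)\,\omega(n)\,[u]G_{-n}=r_{-1,0}(n,\eta\,\omega(n)).
$$
The polynomial $[u]G_{-n}$ has weight exactly $d-1$, since it contains $p_1^{d-1}$. The right side has smaller weight. Lemma~\ref{interp}, applied where $\omega(n)=1$, gives $\eta=1$.

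So $\ell=0$ at all these points, and $r_{\delta,m}(n,\omega(n))=0$ on $\Lambda_h$. If $|\delta|+m<2N$, then $r_{\delta,m}$ has weight less than $d$. Lemma~\ref{interp} then shows that $r_{\delta,m}(\,\cdot\,,\omega_0)$ is identically zero for every $N$th root of unity $\omega_0$. Hence at \emph{every} eigenvalue on $V_g^+$,
\begin{equation}\label{exact}
\ell(uz^m)=0\quad(m\leq2N-2),\qquad\ell(u^{1-N}z^m)=0\quad(m\leq N).
\end{equation}

We show that this forces $\ell=0$. Both $G_n(u)$ and $G_{-n}(u^{-1})$ solve the equation $U\partial G=(h\,\partial U-\alpha)G$. Integration by parts gives
\begin{equation}\label{ode}
\ell\big(U\partial f+(g\,\partial U-\alpha)f\big)=0
\end{equation}
for every Laurent polynomial $f$. For a polynomial $a(z)$ put $\ell'(a)=\ell(ua)$ and $\ell''(a)=\ell(u(u-u^{-1})a)$. By (\ref{exact}), $\ell'$ vanishes in degrees at most $2N-2$.

Let $\deg a\leq N-2$. From $2u^{-N}=C_N-(u-u^{-1})U$ and (\ref{exact}) we get $\ell''(Ua)=0$. Taking $f=ua$ in (\ref{ode}) gives
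$$
\ell'\big((U-\alpha)a\big)+\ell''\Big(U\frac{da}{dz}+g\frac{dU}{dz}a\Big)=0,
$$
so $\ell''(a\,dU/dz)=0$ as well. As $U$ has simple roots, the polynomials $Ua$ and $a\,dU/dz$ span all polynomials of degree at most $2N-3$. Therefore $\ell(u^k)=0$ for $|k-1|\leq2N-2$, and in particular for $|k|\leq N-1$.

Finally take $f=u^k$ in (\ref{ode}). The argument of $\ell$ has extreme terms $(k\pm g(N-1))u^{k\pm(N-1)}$. Induction on $k>0$ and on $k<0$ gives $\ell=0$. Hence $n\in\Lambda_h$. \qed

\paragraph{Theorem~\ref{closed}}
Since $b_1(Y)\geq2$ and $w$ is admissible, $H_2(Y;\ZZ)$ has a basis $\sigma_1,\sigma_2,\dots$ with $w\cdot\sigma_1\equiv-1$ and $w\cdot\sigma_s\equiv0\bmod N$ for $s>1$. Consider the classes $\sigma=\sigma_1+\sum_{s>1}k_s\sigma_s$. Each is primitive, so it is represented by a connected surface of positive genus. After changing $w$ by a multiple of $N$ we have $w\cdot\sigma=-1$. By Theorem~\ref{eigen} the $A_j(\sigma)$ have integer eigenvalues on $I^+(Y)$. These classes generate $H_2(Y;\ZZ)$, which gives the decomposition.

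From now on we forget the last coordinate of $\Gamma$, so that $Z$ and $\chi_g$ are Laurent polynomials in the $t_j$. Put
$$
\Xi(\varphi)=\prod_j\frac{\Delta_\varphi(t_j)-\Delta_\varphi(1)}{t_j-2+t_j^{-1}}.
$$
We have $\Delta_\varphi(t)=\prod_s(t+t^{-1}-x_s-x_s^{-1})$. So Lemmas~\ref{B}(a) and~\ref{two} say that $\chi_g=\pm\Xi$ when $x_g=1$. Both sides are symmetric polynomials in the $x_s+x_s^{-1}$. Their difference is therefore divisible by $\prod_s(2-x_s-x_s^{-1})$, that is,
\begin{equation}\label{div}
\chi_g(\varphi)=\pm\Xi(\varphi)+\Delta_\varphi(1)\,\Omega(\varphi)
\end{equation}
for a regular function $\Omega$ on $Sp(2g,\CC)$.

Fix a class $\sigma$ as above, and substitute into (\ref{div}) the family $\varphi_k$ of Lemma~\ref{trace}, in the genus given there. For any $\varphi$, both $\chi_g(\varphi_k)$ and $\Xi(\varphi_k)$ have degree at most $N-1$ in each $k_s$. For generic $\varphi$, the polynomial $\Delta_{\varphi_k}(1)$ has degree exactly one in each $k_s$. Hence $\Omega(\varphi_k)$ has degree at most $N-2$ in each $k_s$, for all $\varphi$. The coefficient of $(k_1\cdots k_l)^{N-1}$ in the last term of (\ref{div}) is thus a multiple of $\Delta_{Y,\sigma}(1)$.

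For $b_1(Y)\geq2$ and $\sigma$ primitive, one has $\Delta_{Y,\sigma}(t)=\pm(t-2+t^{-1})\Delta_Y^\sigma(t)$, where $\Delta_Y^\sigma$ is the image of $\Delta_Y$ under $\lambda\mapsto t^{\lambda(\sigma)}$ \cite[Theorem~5.1]{Mc}. In particular $\Delta_{Y,\sigma}(1)=0$. Taking top coefficients in (\ref{div}) gives
\begin{equation}\label{one}
Z(Y,\sigma)=\pm\prod_j\frac{\Delta_{Y,\sigma}(t_j)}{t_j-2+t_j^{-1}}=\pm\prod_j\Delta_Y^\sigma(t_j).
\end{equation}
Only finitely many elements of $H$ occur on the two sides of the formula in the theorem. We can choose the $k_s$ in the definition of $\sigma$ so that $\sigma$ takes distinct values on them. Then (\ref{one}) is that formula. \qed

\paragraph{Theorem~\ref{knot}}
Take $Y=K^T$, which has $b_1=3$, and form $\widehat\Sigma$ from a Seifert surface of genus $g$. A Dehn twist along $R$ takes $\widehat\Sigma$ to a connected surface of genus $g+1$ in the class $\sigma=\widehat\Sigma-R$, and $w\cdot\sigma=-1$. The $A_j(R)$ are nilpotent on $I^+(Y)$, so $A_j(\sigma)$ and $A_j(\widehat\Sigma)$ have the same generalized eigenspaces. By Theorem~\ref{eigen} their eigenvalues lie in $\Lambda_g$.

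The homology of the infinite cyclic cover dual to $\widehat\Sigma$ is the Alexander module of $K$ plus two copies of $\ZZ[t^{\pm1}]/(t-1)$, generated by $c$ and $c'$. The twist is a diffeomorphism, so
$$
\Delta_{Y,\sigma}(t)=\pm(t-2+t^{-1})\Delta_K(t).
$$
The theorem now follows from (\ref{one}). \qed

\end{document}
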